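\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dpr}[1]{\langle #1\rangle}

\begin{document}

\title[Baxter equations and separation of variables]{Baxter equations and separation of variables for elliptic Calogero--Moser systems via Dunkl operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use Dunkl operators to reduce the elliptic Calogero--Moser system of any reduced irreducible root system to a problem in one variable. In the quantum case, the joint eigenvalues of the $n$ Hamiltonians are shown to be exactly the eigenvalues of an $n$-parameter boundary value problem for one explicit linear ODE system, a Baxter equation. Its coefficient is a classical Lax matrix of the dual root system. In the classical case we map the spectral curve of the same matrix into the Liouville torus. This gives algebraic separated variables, B\"acklund transformations with the spectrality property, and an integrable time discretisation, for all types. The separated variables are finitely-valued, and we prove that this is unavoidable: the systems of types $F_4$, $E_6$, $E_7$, $E_8$ admit no single-valued Weyl-invariant separation of variables, even after free particles are added.
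\end{abstract}

\maketitle

\section{Introduction}

A Lax matrix with a spectral parameter is expected to solve a system, and not only to produce its integrals. The model example is the elliptic Calogero--Moser system of $n$ particles,
\[
H=\frac12\sum_i p_i^2-k^2\sum_{i<j}\wp(x_i-x_j),
\]
with Krichever's Lax matrix $L(z)$ and its spectral curve \cite{Kr}
\begin{equation}\label{curve0}
\det(u-L(z))=0 .
\end{equation}
This system has canonical coordinates $(z_j,u_j)$ in which each pair satisfies \eqref{curve0}, so the variables separate \cite{Sk,KNS}. It has commuting B\"acklund transformations attached to the points of \eqref{curve0}, which discretise the flow \cite{Wo,NP,KS}. In Sklyanin's programme \cite{Sk} one then quantises \eqref{curve0}. The result should be a \emph{Baxter equation}: an equation in one variable which determines the spectrum of the whole many-body problem.

For other root systems, Lax matrices with a spectral parameter were found in \cite{DP,BCS} and interpreted geometrically in \cite{HM}. Chalykh \cite{Ch} derived them from the elliptic Dunkl operators of \cite{BFV}, building on \cite{EFMV}, and proved that they are isospectral for all commuting flows. In type $BC_n$ this leads to spectral curves of genus $n$ \cite{ACL1}. For the exceptional root systems, however, we know of no earlier construction of separated variables, of a time discretisation, or of a Baxter equation. Here we give a uniform construction of all three, and show that one feature of type $A$ cannot be kept.

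Everything comes from one matrix. Let $R$ be a root system of rank $n$ with Weyl group $W$, basic invariants $f_1,\dots,f_n$ and couplings $k_\alpha>0$. Let $\omega$ be a fundamental coweight with stabiliser $W'$. On the $W'$-invariants of the coinvariant algebra $\C[\lambda]/(f_1,\dots,f_n)$ consider
\begin{equation}\label{Lz}
L(z)=\sum_{j=1}^n c_j\,\partial_\omega f_j(\lambda)+\sum_{\alpha:\ \alpha(\omega)>0}k_\alpha\,\alpha(\omega)\Big(\frac1{\alpha^\vee(\lambda)}+\sigma_{\alpha^\vee(\lambda)}\big(\alpha(\omega)z\big)\,s_\alpha\Big),
\end{equation}
where $\sigma_\mu(z)$ is the function \eqref{sigma}. This is a matrix of size $|W/W'|$; the smallest sizes for $E_6,E_7,E_8$ are $27$, $56$, $240$. The parameters $c_j$ are related to the values of the Hamiltonians by a polynomial automorphism of $\C^n$. The spectral curve of $L(z)$ is that of Chalykh's Lax matrix for the dual root system.

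Our first result (Theorem \ref{baxter}) is that $\Phi'=L(z)\Phi$ is a Baxter equation. The quantum system has a regular joint eigenfunction with given eigenvalues if and only if this equation has a nonzero solution on an interval with prescribed decay at both ends. No quantum corrections to $L(z)$ are needed. The proof goes through an elliptic version, of finite rank, of the Matsuo--Cherednik correspondence \cite{Ma,C1} (Theorem \ref{kz}).

Our second result (Theorems \ref{sov} and \ref{bt}) is classical. The system has algebraic canonical coordinates lying on the spectral curve of $L(z)$, and is integrated by inverting abelian integrals on that curve. It has commuting B\"acklund transformations with the spectrality property, whose continuum limit is the Calogero--Moser flow. It also has a birational canonical transformation of infinite order which preserves all the Hamiltonians.

These separated variables are finitely-valued functions on the phase space. Our third result (Theorem \ref{nogo}) says that in types $F_4,E_6,E_7,E_8$ there are no single-valued ones, whatever Lax matrix or family of curves is used.

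Several ideas come from earlier work. Flat elliptic connections with values in rational Cherednik algebras were studied by Toledano Laredo and Yang \cite{TY}, and ours is of that kind; what we add is its equivalence with the Calogero--Moser eigenvalue problem. A different elliptic correspondence, based on affine root systems, is in \cite{C2}. The symmetry between positions and spectral parameters underlies \cite{EFMV,Ch} and was applied to spectral curves of rank one in \cite{ACL2}. Restricting an eigenfunction to a line gives the separated function for Jack polynomials in \cite{KMS}. That $n$ B\"acklund transformations compose to a separation of variables is an idea of Kuznetsov and Sklyanin \cite{KS}, and their description as translations on Liouville tori is developed in \cite{KV}. We do not treat the twisted, $BC_n$ or relativistic systems.

Section \ref{s2} constructs the matrix $L(z)$. Section \ref{s3} treats the quantum system. In Section \ref{s4} we complete the Liouville tori and map the spectral curve into them. Section \ref{s5} contains the separation of variables and the B\"acklund transformations, and Section \ref{s6} the non-existence theorem.

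\section{Dunkl operators and dual Lax matrices}\label{s2}

\subsection{}\label{setting}
Let $R$ be a reduced irreducible root system of rank $n$ in a Euclidean space $V_\R$, with complexification $V$, Weyl group $W$, and coroot and coweight lattices $Q^\vee\subset P^\vee$. We write $\alpha(x)=\dpr{\alpha,x}$ and $\alpha^\vee=2\alpha/\dpr{\alpha,\alpha}$. Fix homogeneous generators $f_1,\dots,f_n$ of $\C[V]^W$, of degrees $d_i$, with $f_1=\frac12\dpr{x,x}$. Then $d_i\ge3$ for $i\ge2$.

Let $\Lambda=\Z+\tau\Z$ with $\operatorname{Im}\tau>0$. A \emph{mirror} is a hyperplane $\alpha(x)=l$ with $\alpha\in R$, $l\in\Lambda$, and $V_\reg$ is the complement of the mirrors. Put
\begin{equation}\label{sigma}
\sigma_\mu(z)=\frac{\theta_1(z-\mu)\,\theta_1'(0)}{\theta_1(z)\,\theta_1(-\mu)} .
\end{equation}
Then $\sigma_\mu(z)=-\sigma_z(\mu)=-\sigma_{-\mu}(-z)=\sigma_\mu(z+1)$, and $\sigma_\mu(z)-z^{-1}+\mu^{-1}$ has no pole along $z=0$ or $\mu=0$.

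Throughout, the couplings $k_\alpha$ are $W$-invariant and \emph{positive}. In the classical statements a common nonzero complex factor can be absorbed into the momenta, so for simply-laced $R$ all nonzero couplings are covered. Positivity enters as follows. If $W_0\subset W$ is a reflection subgroup with roots $R_0$ and $R_0^+=R_0\cap R_+$, then
\begin{equation}\label{K}
K_0=\sum_{\alpha\in R_0^+}k_\alpha(1-s_\alpha)
\end{equation}
acts on any unitary $W_0$-module as a non-negative Hermitian operator whose kernel is the space of invariants.

The elliptic Dunkl operators with dynamical variable $\lambda\in V$ are the commuting operators
\[
y_\xi(\lambda)=\partial_\xi-\sum_{\alpha\in R_+}k_\alpha\,\alpha(\xi)\,\sigma_{\alpha^\vee(\lambda)}(\alpha(x))\,s_\alpha,\qquad \xi\in V .
\]
Their classical versions $y^c_\xi(\lambda)$ have $\dpr{p,\xi}$ in place of $\partial_\xi$. The \emph{dual system} has root system $R^\vee$, couplings $k_\alpha\dpr{\alpha,\alpha}/2$, positions $\lambda$ and momenta $\eta$. Let $H_i^\vee(\lambda,\eta)=f_i(\eta)+\dots$ be its classical Hamiltonians, where the dots stand for terms of lower degree in the momenta. We use the following results of \cite[Proposition 5.1 and \S\S\,5.1, 5.5]{Ch}, with $t=1$ and $c_\alpha=-k_\alpha$ in the notation used there.

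\smallskip
(A) \emph{The operator $H_i^\vee(\lambda,y(\lambda))$ is regular near $\lambda=0$. Its value at $\lambda=0$ acts on $W$-invariant functions as a differential operator $\widehat H_i=f_i(\partial)+\dots$. These are the commuting quantum Hamiltonians.}

\smallskip
(B) \emph{The element $H_i^\vee(\lambda,y^c(\lambda))$ does not depend on $\lambda$ and contains no nontrivial group elements. It is the classical Hamiltonian $H_i(x,p)=f_i(p)+\dots$.}

\smallskip
The $H_i$ Poisson commute. They are $W$-invariant, holomorphic for $x\in V_\reg$, and periodic under $P^\vee+\tau P^\vee$. The first Hamiltonians are
\begin{align*}
H_1&=\tfrac12\dpr{p,p}-\tfrac12\sum_{\alpha\in R_+}k_\alpha^2\dpr{\alpha,\alpha}\wp(\alpha(x)),\\
\widehat H_1&=\tfrac12\Delta-\tfrac12\sum_{\alpha\in R_+}k_\alpha(k_\alpha-1)\dpr{\alpha,\alpha}\wp(\alpha(x))+\mathrm{const}.
\end{align*}
We write $H=(H_1,\dots,H_n)$, with values $b\in B=\C^n$.

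\subsection{}
Since $\sigma_z(\mu)=-\sigma_\mu(z)$, the classical Dunkl operators of the dual system, with dynamical variable $x$, are
\begin{equation}\label{dual}
y^\vee_\xi(x)=\dpr{\eta,\xi}+\sum_{\alpha\in R_+}k_\alpha\,\alpha(\xi)\,\sigma_{\alpha^\vee(\lambda)}(\alpha(x))\,s_\alpha ,
\end{equation}
where $s_\alpha$ now acts on $(\lambda,\eta)$. Each summand is unchanged under $\alpha\mapsto-\alpha$.

\begin{lemma}\label{sym}
We have $H_i(x,y^\vee(x))=H_i^\vee(\lambda,\eta)$.
\end{lemma}

\begin{proof}
Let the operators \eqref{dual} act on functions on a generic orbit $\{(w\lambda,w\eta)\}_{w\in W}$. A joint eigenvector $v$ with eigenvalue $p$ satisfies
\[
\dpr{p,\xi}v(w)=\dpr{w\eta,\xi}v(w)+\sum_{\alpha\in R_+}k_\alpha\,\alpha(\xi)\,\sigma_{\alpha^\vee(w\lambda)}(\alpha(x))\,v(s_\alpha w).
\]
Replace $\xi,\alpha$ by $w\xi,w\alpha$. The result says that $w\mapsto v(w^{-1})$, as a function on the orbit of $(x,p)$, is a joint eigenvector of $y^c(\lambda)$ with eigenvalue $\eta$. By (B), $H_i(x,p)=H_i^\vee(\lambda,\eta)$. For large generic $\eta$ the matrices $y^\vee_\xi(x)$ have $|W|$ distinct joint eigenvalues, so such vectors $v$ form a basis. The lemma follows.
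\end{proof}

\subsection{}\label{charts}
We need coordinates in which the Hamiltonians are regular on the mirrors. Call $x_0\in V$ \emph{admissible} if every mirror through $x_0$ has the form $\alpha(x)=0$. Let $R_0$ be the set of these roots; they generate the stabiliser $W_0$ of $x_0$. Choose homogeneous generators $g_1,\dots,g_n$ of $\C[V]^{W_0}$, of degrees $e_j$, and put
\begin{equation}\label{chart}
q_j=g_j(x-x_0),\qquad p=\pm\rho_0(x)+\sum_{j=1}^n a_j\nabla q_j,\qquad \rho_0(x)=\sum_{\alpha\in R_0^+}\frac{k_\alpha\,\alpha}{\alpha(x)} .
\end{equation}
The form $\dpr{\rho_0,dx}$ is closed, so $\Omega=\sum dp_i\wedge dx_i$ becomes $\sum da_j\wedge dq_j$. We call $(q,a)$ the \emph{chart} at $x_0$, and take the sign $+$ unless stated otherwise.

\begin{lemma}\label{key}
For either sign the following hold, and likewise for the dual system.

(i) In the chart, $H_i=h_i(q,a)$ is holomorphic near $q=0$ and polynomial in $a$.

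(ii) Set $\deg a_j=e_j$. There is an isomorphism of graded algebras $\iota:\C[V]^{W_0}\to\C[a]$ such that $h_i(0,a)=\iota(f_i)+(\text{terms of lower degree})$. In particular, $a\mapsto h(0,a)$ is a finite map of degree $|W/W_0|$.

(iii) If $\xi$ is fixed by $W_0$, then $\iota(\dpr{\xi,\cdot})=\sum_j a_j\,\partial_\xi g_j(0)$.
\end{lemma}

\begin{proof}
Let $U$ be a small ball around $x_0$. Extend $p(x)$ from \eqref{chart} to $WU$ by equivariance. Then the $y^c_\xi(\lambda)$, with $\lambda$ generic and fixed, act on meromorphic functions on $WU$. For the sign $-$ we twist the action of $W$ by the sign character. On $U$, the operator $y^c_\xi(\lambda)$ differs from
\[
\pm D^0_\xi,\qquad D^0_\xi=\sum_{\alpha\in R_0^+}k_\alpha\frac{\alpha(\xi)}{\alpha(x)}(1-s_\alpha),
\]
by terms with holomorphic coefficients, and similarly on the translates of $U$. So it preserves holomorphic functions. Applying (B) to the function $1$ shows that $H_i(x,p(x))$ is holomorphic. It is $W_0$-invariant, which gives (i).

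Put $S=\sum a_jg_j$ and $T_\xi=\partial_\xi S\pm D^0_\xi$, acting on $\C[V]$. These are the classical rational Dunkl operators of $W_0$ after the substitution $p=\pm\rho_0+\nabla S$, so they commute. By \cite[Lemma 2.2]{EFMV}, for $g\in\C[V]^{W_0}$ the operator $g(T)$ is multiplication by a function. This function is the invariant polynomial $g(T)1$. Let $\iota(g)\in\C[a]$ be its value at $x=0$. Then $\iota$ is a homomorphism of graded algebras, and (iii) is clear.

Suppose that $\iota(g_1),\dots,\iota(g_n)$ all vanish at $a$. The $T_\xi$ act on $\C[V]/(g_1,\dots,g_n)$ and satisfy $g_j(T)=0$ there. So they are nilpotent and have a common null vector $v\ne0$. For an orthonormal basis $\xi_i$,
\begin{equation}\label{euler}
\sum_i\dpr{x,\xi_i}\,T_{\xi_i}=\pm K_0+\sum_j e_ja_jg_j .
\end{equation}
Hence $K_0v=0$, so $v$ is invariant and therefore constant. Thus all $\partial_\xi S$ lie in the ideal $(g_1,\dots,g_n)$. Averaging over $W_0$ gives $\sum a_j\,dg_j=\sum g_j\beta_j$ with invariant $1$-forms $\beta_j$. The $dg_j$ are a basis of the invariant $1$-forms over $\C[V]^{W_0}$ \cite{So}, so $a=0$. Therefore $\C[a]$ is finite over the image of $\iota$, and $\iota$ is injective by dimension. Both algebras have the same Hilbert series, so $\iota$ is bijective.

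Now substitute $x=x_0+\varepsilon x'$ and replace $a_j$ by $\varepsilon^{-e_j}a_j$. Then $p=\varepsilon^{-1}p'$ with $p'=\pm\rho_0(x')+\nabla S(x')$. As $\varepsilon\to0$, the matrix of $\varepsilon y^c_\xi(\lambda)$ on the orbit of $(x,p)$ becomes block diagonal with respect to the cosets $wW_0$. The block of $W_0$ is the rational Dunkl operator at $(x',p')$. By (B), $\varepsilon^{d_i}H_i$ tends to $(f_i(T)1)(x')$. The convergence is locally uniform off the hyperplanes $\alpha(x')=0$, $\alpha\in R_0$, hence everywhere by the maximum principle. Setting $x'=0$ proves (ii).

For the dual system, use Lemma \ref{sym} in place of (B).
\end{proof}

\subsection{}\label{defL}
Apply Lemma \ref{key} to the dual system at $\lambda=0$. The substitution is
\begin{equation}\label{eta}
\eta(\lambda)=\sum_{\alpha\in R_+}\frac{k_\alpha\,\alpha}{\alpha^\vee(\lambda)}+\sum_{j=1}^n c_j\nabla f_j(\lambda),\qquad\text{and we put}\quad b_i=H_i^\vee(\lambda,\eta(\lambda))\big|_{\lambda=0}.
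\end{equation}
By part (ii), $c\mapsto b$ is a polynomial automorphism of $\C^n$, and we regard $c$ as a function of $b\in B$. The operators \eqref{dual} become
\begin{equation}\label{L}
L_\xi(x)=\sum_{j=1}^nc_j\,\partial_\xi f_j(\lambda)+\sum_{\alpha\in R_+}k_\alpha\,\alpha(\xi)\Big(\frac1{\alpha^\vee(\lambda)}+\sigma_{\alpha^\vee(\lambda)}(\alpha(x))\,s_\alpha\Big).
\end{equation}
They act on holomorphic germs at $\lambda=0$ and commute with multiplication by invariants. So they act on the coinvariant algebra
\[
N=\C[\lambda]/(f_1,\dots,f_n)=\bigoplus_{d\ge0}N_d,\qquad \dim N=|W|,\quad N_0=N^W=\C .
\]
We write $v_d$ for the component of $v\in N$ in $N_d$. From \eqref{L} and the commutativity of Dunkl operators,
\begin{equation}\label{flat}
[L_\xi,L_\zeta]=0,\qquad \partial_\xi L_\zeta=\partial_\zeta L_\xi,\qquad L_{w\xi}(wx)=wL_\xi(x)w^{-1},
\end{equation}
where the derivatives are in $x$. Also $L_\xi$ is $Q^\vee$-periodic. Suppose that every mirror through $x_0$ has the form $\alpha(x)=l$ with $l\in\Z$, and let $R_0$ be the set of these roots. Then near $x_0$
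\begin{equation}\label{res}
L_\xi(x)=D_\xi+\sum_{\alpha\in R_0^+}\frac{k_\alpha\,\alpha(\xi)}{\alpha(x-x_0)}\,s_\alpha+G_\xi(x),\qquad D_\xi=\sum_{\alpha\in R_+}\frac{k_\alpha\,\alpha(\xi)}{\alpha^\vee(\lambda)}(1-s_\alpha),
\end{equation}
where $G_\xi(x)$ is holomorphic and does not lower the degree. The operators $D_\xi$ lower the degree by one. By the dual version of \eqref{euler}, their joint kernel is $N_0$. That is,
\begin{equation}\label{inj}
D:N_d\to V^*\otimes N_{d-1}\quad\text{is injective for }d>0 .
\end{equation}

\begin{prop}\label{spec}
For $x\in V_\reg$, the joint eigenvalues of the $L_\xi(x)$ on $N$ are exactly the solutions $p$ of $H(x,p)=b$.
\end{prop}

\begin{proof}
By Lemma \ref{sym}, $N$ is a module over the algebra $\C[p]/(H_i(x,p)-b_i)$, which has dimension $|W|$. By \eqref{inj}, every nonzero submodule contains a vector $v$ with $v_0\ne0$. So the functional $v\mapsto v_0$ generates $N^*$. By dimension, $N^*$ is free of rank one.
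\end{proof}

\subsection{}\label{omega}
From now on $\omega$ is a fundamental coweight, $W'$ is its stabiliser, $R'$ is the root system of $W'$, and $\ell=|W/W'|$. The roots of $R'$ do not contribute to $L_\omega(x)$, so we may put $x=z\omega$. By \eqref{flat} the result commutes with $W'$. Its restriction to $N'=N^{W'}$ is the $\ell\times\ell$ matrix $L(z)$ of \eqref{Lz}. We put
\[
\chi(z,u;b)=\det(u-L(z)).
\]

As an illustration, take $R=A_1$ with $V=\C$, $\alpha(x)=x$ and $\omega=1$. In the basis $1,\alpha^\vee(\lambda)$ of $N$,
\[
L(z)=\begin{pmatrix}kr&2k\\ b/k-\frac k2(r^2-\wp)&-kr\end{pmatrix},\qquad r=\frac{\theta_1'(z)}{\theta_1(z)} .
\]
Here $\chi=u^2-k^2\wp(z)-2b$. The first component of a solution of $\Phi'=L\Phi$ satisfies the Lam\'e equation $\psi''=(k(k-1)\wp+2b+\mathrm{const})\psi$.

\section{The Baxter equation}\label{s3}

\subsection{}
By \eqref{flat}, the system
\begin{equation}\label{KZ}
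\partial_\xi\Psi=L_\xi(x)\Psi,\qquad \xi\in V,
\end{equation}
for an $N$-valued function $\Psi(x)$ is compatible.

\begin{theorem}\label{kz}
On a simply connected domain in $V_\reg$, the map $\Psi\mapsto\psi=\Psi_0$ is an isomorphism from the solutions of \eqref{KZ} onto the solutions of
\begin{equation}\label{eig}
\widehat H_i\psi=b_i\psi,\qquad i=1,\dots,n .
\end{equation}
\end{theorem}

\begin{proof}
It is enough to work on a small ball $U$ with disjoint $W$-translates. Holomorphic functions of $\lambda$ near $0$ form a free module over the invariant ones. So \eqref{L} defines a flat connection of rank $|W|$ which depends holomorphically on the parameters $f_j(\lambda)$, and \eqref{KZ} is its value at $f_j=0$. Hence any solution of \eqref{KZ} lifts to a holomorphic function $\Psi(x,\lambda)$, for $x\in U$ and small $\lambda$, satisfying the same equations. Its value $\Psi(x,0)$ is $\psi(x)$.

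Extend it to $x\in WU$ by $\Psi(wx,w\lambda)=\Psi(x,\lambda)$. The equations still hold, by \eqref{flat}. Now $\Psi(x,s_\alpha\lambda)=\Psi(s_\alpha x,\lambda)$, so for generic $\lambda$ they read
\[
y_\xi(\lambda)\Psi(\cdot,\lambda)=\dpr{\eta(\lambda),\xi}\,\Psi(\cdot,\lambda).
\]
Therefore $H_i^\vee(\lambda,y(\lambda))\Psi=H_i^\vee(\lambda,\eta(\lambda))\Psi$. Let $\lambda\to0$. The function $\Psi(\cdot,0)$ is $W$-invariant, so (A) and \eqref{eta} give \eqref{eig}.

If $\Psi_0,\dots,\Psi_{d-1}$ vanish identically, the component of \eqref{KZ} in degree $d-1$ gives $D_\xi\Psi_d=0$. Then $\Psi_d=0$ by \eqref{inj}. So our map is injective. Finally, the symbols of the $\widehat H_i$ are the $f_i$, so every derivative of a solution of \eqref{eig} is a linear combination of $|W|$ fixed derivatives. Hence \eqref{eig} has at most $|W|$ independent solutions, and the map is onto.
\end{proof}

\subsection{}
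Let $\varphi$ be the highest root. Let $C\subset V_\R$ be the open alcove $0<\alpha(x)<1$, $\alpha\in R_+$. The points $z\omega$ with $0\le z\le z_*=1/\varphi(\omega)$ form an edge of $\overline C$. Put
\[
\delta(x)=\prod_{\alpha\in R_+}\big(\sin\pi\alpha(x)\big)^{k_\alpha},\qquad
\delta_\omega(z)=\prod_{\alpha\in R_+\setminus R'}\big(\sin\pi\alpha(\omega)z\big)^{k_\alpha}.
\]

\begin{defi}
A nonzero solution $\psi$ of \eqref{eig} on $C$ is a \emph{regular eigenfunction} if $\psi/\delta$ extends to an analytic function on $V_\R$ invariant under $W\ltimes Q^\vee$. The \emph{joint spectrum} is the set of $b\in B$ for which a regular eigenfunction exists.
\end{defi}

This is the usual boundary condition. In the trigonometric case it selects the Heckman--Opdam polynomials.

\begin{theorem}\label{baxter}
A point $b$ lies in the joint spectrum if and only if the equation
\begin{equation}\label{Bax}
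\frac{d\Phi}{dz}=L(z)\,\Phi,\qquad 0<z<z_*,
\end{equation}
has a nonzero solution with $\Phi/\delta_\omega$ bounded. In that case $\Phi$ and the regular eigenfunction $\psi$ are both unique up to a factor, and $\Phi_0/\delta_\omega$ is proportional to the restriction of $\psi/\delta$ to the edge.
\end{theorem}

By \eqref{Lz}, the $n$ spectral parameters $c_j$ enter this boundary value problem linearly.

For the proof put $F=\Psi/\delta$. Then \eqref{KZ} becomes
\begin{equation}\label{KZF}
\partial_\xi F=\Theta_\xi F,\qquad \Theta_\xi=L_\xi-\pi\sum_{\alpha\in R_+}k_\alpha\,\alpha(\xi)\cot\pi\alpha(x),
\end{equation}
which is equivariant under $W\ltimes Q^\vee$. For $x_0\in V_\R$ let $R_0=\{\alpha:\alpha(x_0)\in\Z\}$. The stabiliser of $x_0$ in $W\ltimes Q^\vee$ is generated by the reflections in the mirrors through $x_0$, and we identify it with its linear part $W_0$. By \eqref{res}, near $x_0$
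\begin{equation}\label{Theta}
\Theta_\xi=D_\xi-\sum_{\alpha\in R_0^+}\frac{k_\alpha\,\alpha(\xi)}{\alpha(x-x_0)}(1-s_\alpha)+\widetilde G_\xi(x),
\end{equation}
where $\widetilde G_\xi$ is holomorphic and does not lower the degree.

\begin{lemma}\label{local}
Evaluation at $x_0$ is an isomorphism from the holomorphic solutions of \eqref{KZF} near $x_0$ onto $N^{W_0}$. These solutions are $W_0$-equivariant.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the Euler field centred at $x_0$, and $\nabla_\xi=\partial_\xi-\Theta_\xi$. By \eqref{Theta}, $\nabla_{\mathcal E}=\mathcal E+K_0-A(x)$, with $A$ holomorphic and $A(x_0)=0$. Expand $F=\sum F^{(j)}$ and $A=\sum A^{(j)}$ into homogeneous terms in $x-x_0$. The equation $\nabla_{\mathcal E}F=0$ reads
\[
(j+K_0)F^{(j)}=\sum_{i\ge1}A^{(i)}F^{(j-i)} .
\]
For $j=0$ this says $F(x_0)\in N^{W_0}$. For $j>0$ we have $\|(j+K_0)^{-1}\|\le1/j$ in a $W$-invariant Hermitian norm. So $F(x_0)$ determines the series, and it converges by the method of majorants.

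It remains to check that $F$ solves the whole system. Flatness gives $(\nabla_{\mathcal E}+1)\nabla_\xi F=0$. The function $\nabla_\xi F$ is a series of homogeneous rational terms of degrees $j\ge-1$. The term of degree $-1$ vanishes because $F(x_0)$ is invariant. The lowest nonzero term would be killed by $j+1+K_0$, which is invertible for $j\ge0$. So $\nabla_\xi F=0$. Equivariance follows from uniqueness.
\end{proof}

\begin{lemma}\label{edge}
If a solution $F$ of \eqref{KZF} on $C$ extends holomorphically to every point of the closed edge, then it extends holomorphically to every point of $\overline C$.
\end{lemma}

\begin{proof}
For $x_0\in\overline C$, let $\mathcal S(x_0)$ be the space of solutions on $C$ which extend holomorphically to $x_0$. Then $\mathcal S(x_0)\subset\mathcal S(x_1)$ for $x_1$ near $x_0$. By Lemma \ref{local}, $\dim\mathcal S$ is constant on each open face, so $\mathcal S$ itself is constant there. Each closed wall of the simplex $\overline C$ omits only one vertex, and so meets the closed edge. Hence $F$ extends across every open wall, equivariantly for the reflection in that wall.

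Let $x_0\in\overline C$, let $U$ be a small complex ball around it, and let $U^\circ$ be the complement of the mirrors in $U$. The fundamental group of $U^\circ/W_0$ is generated by the half-turns around the walls of $C$ through $x_0$ \cite{Br}. We have just seen that these fix $F$. So $F$ extends to a single-valued equivariant solution on $U^\circ$.

Every mirror in $U$ is a $W_0$-image of a wall, so $F$ is holomorphic at some point of it lying on no other mirror. Such points form a connected set, and the negative Laurent coefficients of $F$ transversal to the mirror are holomorphic on it. So these coefficients vanish identically. Thus $F$ is holomorphic outside codimension two, and therefore on $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{baxter}]
On the open edge the only mirrors are those of $R'$, and $\Theta_\omega=L(z)-\delta_\omega'/\delta_\omega$ on $N'$. So $\Phi$ solves \eqref{Bax} if and only if $\phi=\Phi/\delta_\omega$ solves $\phi'=\Theta_\omega(z\omega)\phi$.

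Let $\psi$ be a regular eigenfunction. By Theorem \ref{kz} there is a solution $F$ of \eqref{KZF} on $C$ with $F_0=\psi/\delta$. Fix $x_0\in\overline C$. We show by induction that each $F_d$ is holomorphic and $W_0$-equivariant near $x_0$. For $d=0$ this is the hypothesis. The component of \eqref{KZF} in degree $d-1$ is
\[
D_\xi F_d=\partial_\xi F_{d-1}+\sum_{\alpha\in R_0^+}\frac{k_\alpha\,\alpha(\xi)}{\alpha(x-x_0)}(1-s_\alpha)F_{d-1}-(\widetilde G_\xi F)_{d-1}.
\]
The right-hand side involves only $F_0,\dots,F_{d-1}$. It is equivariant, and it is holomorphic because $(1-s_\alpha)F_{d-1}$ vanishes on the mirror of $\alpha$. By \eqref{inj}, $D$ has an equivariant left inverse, which completes the induction. So $F$ is holomorphic near $\overline C$. By Lemma \ref{local}, $\phi(z)=F(z\omega)$ is nonzero and lies in $N'$. It is the required bounded solution.

Conversely, let $\phi\ne0$ be a bounded solution. Let $x_0$ be an end of the edge and $s>0$ the distance to it in the variable $z$. By \eqref{Theta},
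\[
\frac{d\phi}{ds}=\Big(-\frac{K_0}{s}+O(1)\Big)\phi .
\]
Decompose $\phi$ into eigenvectors $\phi_\mu$ of $K_0$. For $\mu>0$ we have $(s^\mu\phi_\mu)'=O(s^\mu)$ and $s^\mu\phi_\mu\to0$, so $\phi_\mu=O(s)$. The component with $\mu=0$ has bounded derivative. Hence $\phi$ has a limit at $s=0$, and this limit lies in $\ker K_0=N^{W_0}$. Moreover $K_0\ge0$ gives $(\|\phi\|^2)'\le\mathrm{const}\,\|\phi\|^2$, so a solution with limit zero vanishes. Therefore, near $x_0$, $\phi$ is the restriction of the holomorphic solution of Lemma \ref{local} with the same limit.

At an interior point of the edge, $\phi(z)\in N'$ likewise determines a holomorphic solution which restricts to $\phi$. By uniqueness these local solutions agree with each other. They define a solution $F$ on $C$ to which Lemma \ref{edge} applies. Then $F_0$ is holomorphic near each point of $\overline C$ and invariant under the stabiliser of that point. So it extends by reflections to an invariant analytic function on $V_\R$. By Theorem \ref{kz}, $\delta F_0$ is a nonzero solution of \eqref{eig}, hence a regular eigenfunction.

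Uniqueness follows from Lemma \ref{local} at $x_0=0$, since $\dim N^W=1$.
\end{proof}

\begin{remark}
The theorem holds for every $\tau$, with no smallness assumption on the nome. It describes all regular eigenfunctions. Their completeness in $L^2(C)$ is a separate question, which we do not address.
\end{remark}

\section{Spectral curves and Liouville tori}\label{s4}

\subsection{}
Fix a lattice $Y$ with $Q^\vee\subset Y\subset P^\vee$. Put $X=V/(Y+\tau Y)$, and let $X_\reg$ be the image of $V_\reg$. The complex phase space $(X_\reg\times V)/W$ is mapped by $(x,H)$ onto $X_\reg/W\times B$. This map is finite of degree $|W|$. Let $M$ be the normalisation of $X/W\times B$ in the function field of the phase space. Then $M$ contains the phase space as a dense open subset, and $H:M\to B$ is projective. By Lemma \ref{key}(i), each chart maps holomorphically to $X/W\times B$. Since a chart is normal, this map lifts to $M$.

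We also need to switch off the interaction. The Hamiltonians with couplings $tk_\alpha$ are $t^{d_i}H_i(x,p/t)$. They are polynomial in $t$ and equal $f_i(p)$ at $t=0$. Let $\mathcal M$ be the corresponding normalisation of $X/W\times B\times\C$. Over $t\ne0$, rescaling identifies $\mathcal M$ with $M\times\C^*$. Let $V^\circ\subset V$ be the set where $W$ acts freely, and embed $V^\circ/W$ in $B$ by means of the $f_i$.

\begin{prop}\label{tori}
There is a Zariski open set $\mathcal B^\circ\subset B\times\C$, invariant under rescaling and containing $V^\circ/W\times\{0\}$, over which $\mathcal M$ is a smooth family of abelian varieties. Over $V^\circ/W\times\{0\}$ this family is $(X\times V^\circ)/W$. Over the nonempty set $B^\circ=\mathcal B^\circ\cap\{t=1\}$, the form $\Omega$ extends to a holomorphic symplectic form on $M$, and the flows of the $H_i$ act on the fibres by translations.
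\end{prop}

\begin{proof}
Let $x_0$ be a generic point of the mirror $\alpha(x)=0$ and let $b$ be generic. Then $W_0=\{1,s_\alpha\}$, and the $q_j$ are local coordinates on $X/W$. By Lemma \ref{key}(ii), each of the two charts at $x_0$ gives $|W|/2$ local sections of $M\to X/W\times B$ near $(x_0,b)$. Sections with different signs are distinct, because $\alpha(x)\dpr{p,\alpha^\vee}\to\pm2k_\alpha$. So they exhaust the covering, and the charts are local coordinates on $M$ at all points over $(x_0,b)$.

The other mirrors are obtained from these by translations from $P^\vee+\tau P^\vee$, which preserve $H$ and commute with $W$ on $X$. Hence $\Omega$ is regular and nondegenerate on $M$ in codimension one. It follows that the Hamiltonian vector fields $\Xi_1,\dots,\Xi_n$ are regular on $\mathcal M$ in codimension one, and so everywhere by normality. They commute and preserve the compact fibres over $B\times\C$. So they integrate to a holomorphic action of $\C^n$ on $\mathcal M$.

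Consider the fibre over $(f(p),0)$ with $p\in V^\circ$. A finite surjective map from an irreducible variety onto a normal one is open, so $X_\reg\times\{p\}$ is dense in this fibre. On that subset the flows are the translations by the vectors $\nabla f_i(p)$, which form a basis of $V$. By analytic continuation, $X_\reg\times\{p\}$ lies in a single orbit, whose stabiliser is the lattice $Y+\tau Y$. This orbit is compact and dense, so it is the whole fibre and is identified with $X$.

The map $\mathcal M\to B\times\C$ is smooth at the points of $X_\reg\times\{p\}$, and the $\Xi_i$ are independent there. By homogeneity both statements hold along the whole fibre. Let $\mathcal B^\circ$ be the set of points whose fibres have these two properties. It is Zariski open by properness, and it is invariant under rescaling. Its fibres are connected, since those over $t=0$ are. So they are projective complex tori. Finally, over $B^\circ$ the form $\Omega$ extends as a nondegenerate form by Hartogs' theorem.
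\end{proof}

We denote the fibre over $b\in B^\circ$ by $A_b$. For the two charts at $x_0=0$, the map $a\mapsto h(0,a)$ is an automorphism of $\C^n$. So the loci $q=0$ give two Lagrangian sections $e_\pm:B\to M$. They extend to sections of $\mathcal M$ by rescaling, and across $t=0$ because $\mathcal M$ is finite over $X/W\times B\times\C$. At $t=0$ both equal $0\in X$.

We take $e_+(b)$ as the origin of $A_b$, and write the points of $A_b$ as $\exp(\sum\theta_i\Xi_i)e_+(b)$. Since $e_+$ is Lagrangian,
\begin{equation}\label{aa}
\Omega=\sum_{i=1}^n db_i\wedge d\theta_i .
\end{equation}
The coordinates $\theta_i$ are additive. So if $\gamma_1,\gamma_2$ are holomorphic maps to $H^{-1}(B^\circ)$ with $H\circ\gamma_1=H\circ\gamma_2$, their fibrewise sum satisfies
\begin{equation}\label{add}
(\gamma_1+\gamma_2)^*\Omega=\gamma_1^*\Omega+\gamma_2^*\Omega .
\end{equation}

\subsection{}
Let $E$ be the quotient of $\C$ by the lattice $\{z:z\omega\in Y+\tau Y\}$. For $Y=P^\vee$ this is $\C/\Lambda$.

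\begin{prop}\label{embed}
(i) The function $\chi(z,u;b)$ is elliptic in $z$ and polynomial in $u,b$. For $b=H^\vee(\lambda,\eta)$ it is the characteristic polynomial of the Lax matrix of \cite[\S\,5]{Ch} for the dual system, that is, of $y^\vee_\omega(z\omega)$ acting on $W'$-invariants.

(ii) Let $\Sigma\subset E\times\C\times B$ be the hypersurface $\chi=0$, taken away from the poles in $z$. There is a rational map $\gamma:\Sigma\dashrightarrow M$ over $B$ with
\begin{equation}\label{pull}
\gamma^*\Omega=du\wedge dz .
\end{equation}

(iii) For generic $b$ the spectral curve $\Sigma_b$ is irreducible. The differentials
\[
\nu_i=\frac{\partial u}{\partial b_i}\,dz=-\frac{\partial\chi/\partial b_i}{\partial\chi/\partial u}\,dz
\]
equal $\gamma^*d\theta_i$. They are holomorphic on its smooth projective model and linearly independent.

(iv) That model has a point $P_0$ over $z=0$ at which $z$ is a local parameter, $\gamma(P_0)=e_+(b)$, and
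\begin{equation}\label{branch}
u=\frac{\kappa'}{z}+\frac{\dpr{\omega,\omega}\,b_1}{\kappa}\,z+O(z^2),\qquad \kappa=\sum_{\alpha\in R_+}k_\alpha,\quad \kappa'=\sum_{\alpha\in R_+\setminus R'}k_\alpha .
\end{equation}
\end{prop}

\begin{proof}
Outside a discrete set of $z$, the point $z\omega$ is admissible with $W_0=W'$. Take $g_1=\dpr{x,\omega}/\dpr{\omega,\omega}$, and let $g_2,\dots,g_n$ depend only on the projection of $x$ to $\omega^\perp$. Then $a_1=\dpr{p,\omega}$, and we call this coordinate $u$. The loci $q_2=\dots=q_n=0$ in these charts glue to a connected manifold $\Gamma$ with coordinates $z,u,a_2,\dots,a_n$. It maps to $M$, and $\Omega$ pulls back to $du\wedge dz$.

By Lemma \ref{key}(ii), $\Gamma$ has $\ell$ points over a generic pair $(z,b)$. Let $u_1,\dots,u_\ell$ be their $u$-coordinates. Take $b_i=\varepsilon^{-d_i}f_i(p')$ with $p'\in V$ generic, and let $\varepsilon\to0$. By Lemma \ref{key}(ii) and (iii),
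\begin{equation}\label{asym}
\{\varepsilon u_1,\dots,\varepsilon u_\ell\}\longrightarrow\{\dpr{\omega',p'}:\omega'\in W\omega\}
\end{equation}
locally uniformly in $p'$. In particular, the $u_j$ are distinct for generic $b$.

We claim that the $u_j$ are the eigenvalues of $L(z)$. Solve $h(q,a)=b$ for $a=a(q)$ near the $j$th point. This gives a solution $p(x)$ of $H(x,p)=b$ of the form \eqref{chart}. Take $x=z\omega+\varepsilon x'$ with $x'\in\omega^\perp$ generic. By Proposition \ref{spec} there is a unit vector $v_\varepsilon\in N$ with $L_\xi(x)v_\varepsilon=\dpr{p(x),\xi}v_\varepsilon$ for all $\xi$. Let $v$ be a limit point of $v_\varepsilon$ as $\varepsilon\to0$. Choosing $\xi=\varepsilon x'$ and using \eqref{res} and \eqref{chart}, we get
\[
\sum_{\alpha\in R'_+}k_\alpha s_\alpha v=\sum_{\alpha\in R'_+}k_\alpha v .
\]
So $v\in N'$ by \eqref{K}. Choosing $\xi=\omega$ gives $L(z)v=u_jv$, which proves the claim. Hence $\chi=\prod_j(u-u_j)$.

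By definition $\chi$ is meromorphic in $z$ and polynomial in $b$. The product formula shows that it is $\Lambda$-periodic in $z$, because $H$ is periodic. The proof of the claim applies equally to the matrices $y^\vee_\xi(x)$ on a generic orbit of $(\lambda,\eta)$. They have the same residues, and their joint eigenvalues are all the solutions of $H(x,p)=H^\vee(\lambda,\eta)$ by the proof of Lemma \ref{sym}. This proves (i).

After dividing $\Gamma$ by the periods of $E$, the map $\Gamma\to\Sigma$ is surjective. It is an isomorphism where the discriminant of $\chi$ in $u$ is nonzero. So $\Sigma$ is irreducible, and we get a holomorphic map $\gamma$ on this Zariski open set, satisfying \eqref{pull}. It lifts the algebraic map $(z\omega,b)$ through the finite morphism $M\to X/W\times B$, so it is algebraic. This proves (ii).

Next use the chart at $x_0=0$, with $g_j=f_j$. Solving $h(q,a)=b$ gives
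\[
p(x)=\rho(x)+\sum_j a_j(q;b)\nabla f_j(x),\qquad \rho=\sum_{\alpha\in R_+}\frac{k_\alpha\,\alpha}{\alpha(x)},
\]
where the $a_j$ are power series in $q$ with coefficients in $\C(b)$. We have $\dpr{\rho,x}=\kappa$ and the standard identity $\dpr{\rho,\rho}=\sum_{\alpha\in R_+}k_\alpha^2\dpr{\alpha,\alpha}\alpha(x)^{-2}$. So evaluating $H_1$ at $x=0$ gives $b_1=\kappa\,a_1(0;b)$.

Near $z\omega$, with $z\ne0$ small, $p-\rho_0$ is holomorphic and $W'$-equivariant. So it is a combination of the $\nabla q_j$ of the chart at $z\omega$, with holomorphic invariant coefficients \cite{So}. Thus $u=\dpr{p,\omega}|_{x=z\omega}$ is one of the $u_j$, and $\gamma\to e_+(b)$ along this branch as $z\to0$. Expanding in $z$ gives \eqref{branch}, and (iv) follows.

This root of $\chi$ embeds the function field of $\Sigma$ into $\C(b)((z))$. So $\C(b)$ is algebraically closed in that function field, and the generic $\Sigma_b$ is irreducible. Comparing \eqref{pull} with \eqref{aa} in the coordinates $(z,b)$ gives $\gamma^*d\theta_i=\nu_i$ on $\Sigma_b$. Hence the $\nu_i$ are holomorphic. Since $W\omega$ spans $V$, \eqref{asym} shows that the matrix $(\partial u_j/\partial b_i)$ has rank $n$ for generic $b$. So the $\nu_i$ are independent, which completes (iii).
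\end{proof}

\begin{remark}
Whatever the genus of $\Sigma_b$, the periods of $(\nu_1,\dots,\nu_n)$ lie in the period lattice of $A_b$, which has rank $2n$. So for every choice of $\omega$, the periods of $u\,dz$ are action variables of the same system.
\end{remark}

\section{Separation of variables and B\"acklund transformations}\label{s5}

\subsection{}
Let $\Sigma^{n}_B$ be the $n$-fold fibre product of $\Sigma$ over $B$, restricted to generic $b$. It has dimension $2n$.

\begin{theorem}\label{sov}
The rational map
\[
\Sigma^n_B\dashrightarrow M,\qquad (P_1,\dots,P_n)\mapsto\gamma(P_1)+\dots+\gamma(P_n),
\]
is dominant and generically finite. The coordinates $(z_j,u_j)$ of the points $P_j$ are therefore algebraic on $M$, with $z_j$ taking values in $E$. They satisfy
\[
\Omega=\sum_{j=1}^n du_j\wedge dz_j,\qquad \chi(z_j,u_j;H_1,\dots,H_n)=0\quad(j=1,\dots,n).
\]
If $t_i$ is the time of the flow of $H_i$, then the motion on a generic level set is given by
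\[
\sum_{j=1}^n\int_{P_0}^{P_j}\nu_i=t_i+\mathrm{const},\qquad i=1,\dots,n .
\]
\end{theorem}

\begin{proof}
By Proposition \ref{embed}(iii) and (iv), the image point has coordinates $\theta_i=\sum_j\int_{P_0}^{P_j}\nu_i$. This gives the last formula. For fixed $b$ the Jacobian of the map is $\det(\nu_i(P_j))$. It is not identically zero, because the $\nu_i$ are independent on an irreducible curve. This gives the first statement. The formula for $\Omega$ follows from \eqref{add} and \eqref{pull}.
\end{proof}

In particular, the Hamilton--Jacobi equations have the separated complete integral $\sum_j\int^{z_j}u(z;b)\,dz$.

\subsection{}
For generic $z\in E$ define an $\ell$-valued algebraic transformation of $M$ by
\[
\mathsf B_z:\ m\mapsto\widetilde m=m+\gamma(z,u;H(m)),\qquad\text{where}\quad\chi(z,u;H(m))=0 .
\]
Also put $\mathsf T(m)=m+e_-(H(m))$.

\begin{theorem}\label{bt}
(i) The transformations $\mathsf B_z$ are canonical, preserve all the $H_i$, and commute with each other.

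(ii) They have the spectrality property. When $z$ is allowed to vary, there is locally a generating function $\mathcal F$ with
\[
d\mathcal F=\dpr{\widetilde p,d\widetilde x}-\dpr{p,dx}-u\,dz ,
\]
and the pair $(z,u)$ lies on the spectral curve.

(iii) As $z\to0$, one branch of $\mathsf B_z$ agrees up to $O(z^3)$ with the flow of $H_1$ for the time $\dpr{\omega,\omega}z^2/2\kappa$.

(iv) The map $\mathsf T$ is a birational canonical transformation of infinite order. It preserves all the $H_i$ and commutes with the $\mathsf B_z$.
\end{theorem}

\begin{proof}
Translations of $A_b$ preserve $H$ and commute. By \eqref{add} and \eqref{pull}, on the space of triples $(m,z,u)$ we have $\widetilde m^*\Omega-m^*\Omega=du\wedge dz$. This gives (i) and (ii).

On the branch \eqref{branch}, $\mathsf B_z$ increases $\theta_i$ by
\[
\int_{P_0}^{(z,u)}\nu_i=\delta_{i1}\frac{\dpr{\omega,\omega}}{2\kappa}\,z^2+O(z^3),
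\]
which is (iii).

The map $\mathsf T$ is canonical by \eqref{add}, since $e_-$ is Lagrangian. Suppose it has finite order. By rescaling and continuity, $e_-$ is then a torsion section over the connected base $\mathcal B^\circ$. It vanishes at $t=0$, so $e_-=e_+$ everywhere. The two charts at $x_0=0$ then give two local sections of $M\to X/W\times B$ through the same point. They must coincide, because the normal variety $M$ is locally irreducible. But along them $\dpr{p,x}$ tends to $\kappa$ and to $-\kappa$, respectively. This is a contradiction.
\end{proof}

\section{The exceptional root systems}\label{s6}

\subsection{}
In type $A$ a point of the phase space determines the separated variables up to order, provided that the centre of mass is kept \cite{KNS}. We now ask whether this can be achieved in general. To allow for a centre of mass, let $X_0$ be any abelian variety of dimension $r\ge0$. Consider $M\times T^*X_0$, with Hamiltonians $H_1,\dots,H_n$ and the $r$ momenta on $X_0$. Its generic level sets are $A_b\times X_0$.

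\begin{defi}\label{single}
A \emph{single-valued separation of variables} consists of an algebraic surface $S$, possibly reducible, a rational $2$-form $\Omega_S$ on it, and a rational map
\[
M\times T^*X_0\dashrightarrow\Sym^{n+r}S,\qquad m\mapsto\{P_1(m),\dots,P_{n+r}(m)\},
\]
with two properties. First, the symplectic form equals $\sum_jP_j^*\Omega_S$. Second, as $m$ runs over a generic level set, the points $P_j(m)$ stay on a curve in $S$, which depends on the level set.
\end{defi}

Rationality on $M$ means that the symmetric functions of the $P_j$ are $W$-invariant, elliptic in $x$ and rational in $p$. No Lax matrix is assumed.

\begin{theorem}\label{nogo}
Let $R$ be of type $F_4$, $E_6$, $E_7$ or $E_8$. Then there is no single-valued separation of variables, for any $\tau$, any positive couplings, and any $Y$ and $X_0$.
\end{theorem}

We deduce this from a statement about the Liouville tori. Let $A$ be the generic fibre of $H:M\to B$, an abelian variety over the field $\C(b)$. The Jacobian of a disconnected curve is the product of the Jacobians of its components.

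\begin{prop}\label{nojac}
For these root systems, there is no smooth projective curve over $\C(b)$ whose Jacobian is isogenous over $\C(b)$ to $A\times X_0$.
\end{prop}

\begin{proof}
Suppose that $A\times X_0\to J$ is such an isogeny. By rescaling, it spreads over a dense open subset of $\mathcal B^\circ$. Its kernel, and the Riemann form of the principal polarisation of $J$, are invariant under monodromy. The fundamental group of this open subset surjects onto that of $\mathcal B^\circ$, so both extend over $\mathcal B^\circ$. The form stays of type $(1,1)$ by continuity, and positive because it is nondegenerate. So $J$ extends to a family of principally polarised abelian varieties over $\mathcal B^\circ$. Every fibre is a product of polarised Jacobians, since this property is closed \cite{Ho}.

Over $V^\circ/W\times\{0\}$ the family $A\times X_0$ is $(X\times X_0\times V^\circ)/W$, by Proposition \ref{tori}. So the kernel and the Riemann form are $W$-invariant there. Hence $W$ acts on a fibre $J_0=\prod_iJ(C_i)$, preserving the polarisation, and its tangent representation is $V\oplus\C^r$ with $\C^r$ trivial. Here the $C_i$ are connected curves of positive genus.

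The decomposition into indecomposable principally polarised factors is unique, so $W$ permutes the tangent spaces $T_i$ of the $J(C_i)$. For exactly one orbit of factors, the sum $T$ of the $T_i$ contains $V$. Thus $T\cong V\oplus\C^{r'}$ for some $r'\ge0$.

Suppose this orbit has more than one element. Then some reflection $s$ moves one of its $T_i$. Since $s-1$ has rank one, $\dim T_i=1$. So $T$ is induced from a character of a subgroup, and $r'\le1$ by Frobenius reciprocity. If $r'=0$, then $W$ is imprimitive on $V$, whereas these four groups are primitive \cite{ST}. If $r'=1$, the character is trivial and $W$ embeds in the symmetric group on $n+1$ letters. But $|W|>(n+1)!$ in all four cases.

So $W$ acts on the Jacobian of one connected curve of genus $g=n+r'\ge4$. By Torelli's theorem, for each $w\in W$ either $w$ or $-w$ comes from an automorphism of the curve. Let $w$ be a product of two reflections, of order three. Then $w=(\pm w)^4$ comes from an automorphism of order three, and the quotient curve has genus $g-2$. The Riemann--Hurwitz formula gives $2g-2\ge3(2g-6)$, that is, $g\le4$. This excludes $E_6,E_7,E_8$, and leaves $F_4$ with $g=4$ and $T=V$.

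In that case no reflection $s$ comes from an automorphism, since a curve of genus $4$ cannot be a double cover of a curve of genus $3$. So $-s$ always does. But the reflections in four orthogonal roots of $F_4$ satisfy $s_4=(-s_1)(-s_2)(-s_3)$, so $s_4$ comes from an automorphism. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nogo}]
Suppose we are given the data of Definition \ref{single}. The symplectic form is nondegenerate, so the map to $\Sym^{n+r}S$ is generically finite. Let $\mathcal C$ be the smooth projective model of the curve swept out by the $P_j$ over the generic level set. It is defined over the field generated by the $n+r$ Hamiltonians. By dimension, the level set $A\times X_0$ maps dominantly and generically finitely to a component
\[
Z=\prod_i\Sym^{n_i}\mathcal C_i
\]
of $\Sym^{n+r}\mathcal C$. Here the $\mathcal C_i$ are the geometric components of $\mathcal C$, and all $n_i\ge1$. The Albanese variety of $Z$ is $J(\mathcal C)$. So we get a surjective homomorphism $A\times X_0\to J(\mathcal C)$, defined over the same field.

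Let $b_i,\theta_i$, $1\le i\le n+r$, be coordinates as in \eqref{aa}. Pull $\Omega_S$ back to the total space of the family of curves. It has the form $\sum_idb_i\wedge\mu_i$, where the $\mu_i$ restrict to meromorphic differentials on $\mathcal C$. Comparing with \eqref{aa} gives $d\theta_i=\sum_jP_j^*\mu_i$ on the level set. So every holomorphic $1$-form on $A\times X_0$ is the pull-back of a meromorphic form on $Z$. That form is holomorphic, because it is a nonzero multiple of the trace of its pull-back.

Hence $A\times X_0\to J(\mathcal C)$ has finite kernel and is an isogeny. Fixing generic values of the $r$ extra momenta, we obtain a contradiction with Proposition \ref{nojac}.
\end{proof}

\begin{remark}
The proof of Proposition \ref{nojac} shows why the classical series behave differently. The case $r'=1$ of permuted elliptic factors is type $A_n$ with its centre of mass, and the case $r'=0$ occurs for $B_n,C_n,D_n$. This agrees with the curves of \cite{Kr,ACL1}. The argument gives no obstruction for $G_2$, and it does not cover coordinates which break the $W$-symmetry.
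\end{remark}

\end{document}
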